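# Cocompact lattices for Kazhdan Kac–Moody buildings

Claude

*Autonomous unpublished manuscript*

## Introduction

By the work of Tits [23], a generalised Cartan matrix and a finite field $\mathbf F_q$ determine a Kac–Moody group and a building $X$ of thickness $q+1$. The group $Aut(X)$ of type preserving automorphisms is locally compact. Dymara and Januszkiewicz [9] discovered that it is a Kazhdan group when the chamber is a compact hyperbolic simplex and $q$ is large. In [10] they extended this to all 2-spherical types.

Their method needs no discrete subgroups. Apart from some two dimensional examples, they left open whether these buildings carry discrete cocompact groups. The lattices supplied by Kac–Moody theory [20] are not cocompact, and the existence question has stayed open for many hyperbolic buildings [22].

We give a positive answer for a family of the buildings considered in [9].

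**Theorem 1.** *Let $q$ be odd, and let $X$ be the Kac–Moody building over $\mathbf F_q$ of the matrix*
$$\begin{pmatrix}2&-1&-1\\-1&2&-1\\-2&-2&2\end{pmatrix}.$$
*Its chamber is the hyperbolic triangle with angles $\pi/3,\pi/4,\pi/4$. Then $Aut(X)$ contains a cocompact lattice $\Gamma$, which acts freely on chambers with $(q+1)^2(q^2+1)$ orbits. The group $\Gamma$ is Gromov hyperbolic, and it is Kazhdan for $q\ge5$.*

The same method works in every rank.

**Theorem 2.** *Let $q$ be any prime power. Let $X$ be the Kac–Moody building over $\mathbf F_q$ whose Dynkin diagram is the complete graph on $m\ge4$ vertices. Then $Aut(X)$ contains a cocompact lattice, simply transitive on the panels of each type. It is Kazhdan if $q$ is large compared with $m$.*

For $m=4$ this is a three dimensional hyperbolic building, whose chamber is the regular ideal tetrahedron.

We add some remarks on the statements and on earlier work.

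1. To our knowledge these are the first cocompact lattices on irreducible non-affine Kac–Moody buildings in the Kazhdan range. Capdeboscq and Thomas [6] treat Weyl groups which are right-angled or free products. The triangle buildings of [7], described as Kac–Moody buildings in [13], have thickness 3.

2. There are obstructions to existence. A complete Kac–Moody group with an affine subdiagram not of type $\widetilde A$ has no cocompact lattice [4, Remark 4.4]. Conjecture 6.6 of [5] predicts that nothing else obstructs. Our theorems support it without settling these cases, since we do not show that $\Gamma$ lies in the closure of the Kac–Moody group. We also do not treat the other matrices of [9].

3. Lattices on *some* building of a given type are easier to obtain. Singer cycles are used for this in [12] and [18], and the groups of Theorem 2 are Singer cyclic lattices in the sense of [18]. Caprace [2] has a Kazhdan lattice on a building of type $(3,4,4)$. The difficulty is to act on Tits' building. For the diagram $\widetilde A_2$, which is the case $m=3$, this is done with division algebras [8], [24].

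4. Tits' group is, modulo its finite centre, a lattice in $Aut(X)\times Aut(X)$ for large $q$ [20]. In Theorem 1 it is then measure equivalent to $\Gamma\times\Gamma$, a product of hyperbolic Kazhdan groups.

The proof regards the chambers of $X$ as the rational points of the Kac–Moody flag variety. On that variety we solve a system of Wronskian equations, similar in form to those of [17]. A solution maps $X$ onto a finite set, and $\Gamma$ is the deck group of this map.

We build the solution residue by residue, as in the Ronan–Tits construction [21, Chapter 7], but in algebraic families. The obstructions then lie in the cohomology of line bundles on Bott–Samelson varieties, as in the characterisation of flag manifolds in [19]. We show that they vanish using Frobenius splitting.

## §1 Generalities about Schubert varieties

Put $k=\mathbf F_q$. Let $W$ be the Weyl group, $\alpha_s$ the simple roots, $\omega_s$ the fundamental weights, and $\rho=\sum\omega_s$. In the *triangle case* (Theorem 1) we call the generators $a,b,c$, so that
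$$\alpha_a=2\omega_a-\omega_b-2\omega_c,\qquad \alpha_b=2\omega_b-\omega_a-2\omega_c,\qquad \alpha_c=2\omega_c-\omega_a-\omega_b .$$
The letters $a,b$ are *long*. In the *complete case* (Theorem 2) we have $\alpha_s=3\omega_s-\rho$.

We say that $w$ *ends with* $y$ if $\ell(wy^{-1})=\ell(w)-\ell(y)$. A generator with which $w$ ends is a *descent*. The descents generate a finite group, and $w$ ends with its longest element. In our two cases there are thus at most two descents.

We use the flag variety $G/B$ of the simply connected Kac–Moody group over $k$, constructed by Mathieu [16]; see also [15, Chapter 8]. We need the following facts.

- It is the union of normal projective Schubert varieties $S_w$. Each $S_w$ is the union of the $B$-orbits indexed by $y\le w$, which are affine spaces of dimension $\ell(y)$.
- Its $k$-points are the chambers of $X$.
- Residues of spherical type $J$ are translates of $P_J/B$, the flag variety of a simply connected semisimple group.
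- A weight $\lambda$ gives a line bundle $L(\lambda)$, whose sections are functions with $f(z\beta)=\lambda(\beta)f(z)$ for $\beta\in B$. It has degree $\langle\lambda,\alpha_s^\vee\rangle$ on $s$-panels, and it is globally generated if $\lambda$ is dominant.

We write $x_s(\xi)$ for the root group of $-\alpha_s$.

A reduced word $w=s_1\cdots s_n$ gives the Bott–Samelson variety $Z_w$. It parametrises the possibly stammering galleries $p_0,\dots,p_n$ of this type which start at the base chamber. It is a tower of $\mathbf P^1$-bundles, and $p_n:Z_w\to S_w$ is birational. By normality, $Z_w$ and $S_w$ have the same sections of $L(\lambda)$.

The divisors $\partial_i=\{p_{i-1}=p_i\}$ have normal crossings and generate the Picard group. Put $\partial=\sum\partial_i$. In additive notation,
$$p_i^*L(\lambda)-p_{i-1}^*L(s_i\lambda)=\langle\lambda,\alpha_{s_i}^\vee\rangle\,\partial_i,\qquad K_{Z_w}=-\partial-L(\rho).\tag{1}$$
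These formulas are rank one computations, as in [1, §2.2].

**Lemma 1.1.** *Let $f$ be a vector valued section of $L(\lambda)$ on $S_w$, with no zero on those $S_y$ for which $\ell(y)<d$. Then its zero set has codimension at least $d$ in $Z_w$ and in each $\partial_i$.*

Proof: We show by induction that a component $V$ of the zero set in the orbit indexed by $y$ has dimension at most $\ell(y)-d$. This is clear if $V$ is a point. Otherwise, since $V$ is affine, $\overline V\setminus V$ has dimension $\dim V-1$. It lies in smaller orbits, so induction applies.

The varieties $Z_w$ and $\partial_i$ map $B$-equivariantly to $S_w$, so their fibres over one orbit are isomorphic. The lemma follows. ∎

**Lemma 1.2.** *If the word for $w$ ends with $st$, then $H^0(Z_w,L(-\alpha_s)-\partial)=0$.*

Proof: Put $n=-\langle\alpha_s,\alpha_t^\vee\rangle$ and $n'=-\langle\alpha_t,\alpha_s^\vee\rangle$, so that $nn'\le2$. On a fibre of $Z_w\to Z_{wts}$ write a section as
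$$\varphi(z\,x_s(\xi)x_t(\eta))=\sum_{j=1}^n\varphi_j(\xi)\eta^j .$$
The first nonzero $\varphi_j$ is a section of $L(-\alpha_s-j\alpha_t)$ on an $s$-panel. It has degree $jn'-2\le0$ and vanishes at $\xi=0$, which is impossible. ∎

## §2 Vanishing theorem

A coset $R=gW_J$ with $|J|=2$ is a *plane* or a *quadrangle*, according to its type $A_2$ or $B_2$. We always take for $g$ its shortest element, and put $\ell(R)=\ell(g)$. A quadrangle of type $\{a,c\}$ is *special* if $g$ ends with $bcb$. Everything said about type $\{a,c\}$ applies to type $\{b,c\}$ after exchanging $a$ and $b$.

**Theorem 2.1.** *We have $H^1(Z_g,L(-\gamma)-\partial)=0$ in the following cases:*

(i) *$R$ is a plane of type $\{s,t\}$ and $\gamma=\alpha_s+\alpha_t$;*

(ii) *$R$ has type $\{a,c\}$ and $\gamma=\alpha_a+\alpha_c$;*

(iii) *$R$ has type $\{a,c\}$, is not special, $\gamma=\alpha_a+2\alpha_c$, and the word for $g$ is suitably chosen.*

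We start with a variant of the vanishing theorems of [1, §2.3] and [14]. Put $\rho^J=\sum_{r\notin J}\omega_r$ and $Z=Z_g$.

**Lemma 2.2.** *Suppose a line bundle has the form $\mathcal L=K_Z+D+N+L(\rho^J)$. Here $N$ is a nef rational class, and $D=\sum\varepsilon_i\partial_i$ with rational $0\le\varepsilon_i<1$. Then $H^i(Z,\mathcal L)=0$ for $i>0$.*

Proof: By (1), $L(\rho^J)$ is a combination $F$ of the $\partial_i$. Its coefficients are $\langle\rho^J,\beta^\vee\rangle$, where $\beta$ runs over the positive roots made negative by $g$. They are positive, since $g$ is shortest in $gW_J$.

Choose an ample rational divisor $H$ supported on $\partial$ with $F-H\ge0$. Moving a small multiple of $F-H$ into $D$, we get $\mathcal L=K_Z+D+A$ with $A$ ample and $0\le D\le\partial$.

Take a divisor $\Theta$ of $L(\rho)$ which misses the point $\bigcap\partial_i$. By the Mehta–Ramanathan criterion [1, Proposition 1.3.11], the anticanonical divisor $\partial+\Theta$ defines a Frobenius splitting. For a power $Q$ of the characteristic, the iterated splitting factors through the effective divisor $(Q-1)(\partial+\Theta)-\lfloor(Q-1)D\rfloor$. So $H^i(Z,\mathcal L)$ embeds in the cohomology of
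$$K_Z+QA+\big(QD-\lfloor(Q-1)D\rfloor\big).$$
The last term is bounded, so Serre vanishing applies for large $Q$. ∎

Proof of Theorem 2.1: By (1), the bundle is $K_Z+L(\rho-\gamma)$. In (i) the weight $\rho-\gamma$ is $5\rho^J$ or $3\rho^J$. In (ii) it is $\omega_c+3\omega_b$. Lemma 2.2 applies with $D=0$.

In (iii) we have $\rho-\gamma=\rho^J+\mu$, where $\mu=\omega_a+3\omega_b-\omega_c$ is not dominant. We correct this with a boundary divisor. We may assume $g\ne1$.

*Step 1. The word.* Write $g=y_1\cdots y_e$, where the *block* $y_j$ is the longest element of the group generated by the descents of $y_1\cdots y_j$. Let $x$ denote a long letter and $\bar x$ the other one. A block is a single letter, or $T=aba$, or $U_x=xcxc$. Adjacent blocks have no common letter, and $y_e=b$. Moreover:

$(*)$ if $y_j$ is a single letter, then $y_1\cdots y_j$ ends neither with $T$ nor with any $U_x$.

Call a block $c$ *heavy* if its left neighbour is $T$, or if both its neighbours are the same letter $x$. Otherwise call it *light*. Working from right to left, spell each $T$ as $aba$ or $bab$ so that every heavy $c$ sits in a subword $xcx$.

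*Step 2. Heavy letters.* Let $i$ be the position of a heavy $c$. On $\partial_i$ the chamber $p_{i-1}=p_i$ can move in its $x$-panel while all others stay fixed. This makes $\partial_i$ a $\mathbf P^1$-bundle. By (1), the divisors $\partial_{i-1},\partial_i,\partial_{i+1}$ have degrees $1,-1,1$ on the fibres. The other $\partial_j$, and $L(\gamma)$, have degree $0$.

So $L(-\gamma)-\partial$ has degree $-1$ on the fibres, and its restriction to $\partial_i$ has no cohomology. This stays true after subtracting other heavy divisors. It is therefore enough to prove vanishing for
$$\mathcal L=L(-\gamma)-\partial-\sum_{i\ \rm heavy}\partial_i .$$

*Step 3. The divisor.* Give each block $y$ a weight $\lambda$ as follows.

| block $y$ | $\lambda$ | $y\lambda$ |
|---|---|---|
| $x$ | $\omega_x$ | $-\omega_x+\omega_{\bar x}+2\omega_c$ |
| light $c$ | $\omega_c$ | $-\omega_c+\omega_a+\omega_b$ |
| heavy $c$ | $2\omega_c$ | $-2\omega_c+2\omega_a+2\omega_b$ |
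| $T$ | $\omega_x$ | $-\omega_{\bar x}+4\omega_c$ |
| $U_x$ following the two blocks heavy $c$, $\bar x$ | $\frac12\omega_x$ | $-\frac12\omega_x+2\omega_{\bar x}$ |
| any other $U_x$ | $\omega_c$ | $-\omega_c+3\omega_{\bar x}$ |

If $T$ follows the two blocks $x,c$, we use this $x$ for it. Otherwise the choice is arbitrary.

Let $\pi_j$ be the chamber of the gallery reached after $y_j$, and put
$$D_j=\pi_j^*L(\lambda_j)-\pi_{j-1}^*L(y_j\lambda_j).$$
By (1), this is a combination of the $\partial_i$ belonging to the block. Its coefficients lie in $[0,1]$, except that a heavy $c$ has coefficient $2$.

If $s$ does not occur in $y_j$, then $\pi_j^*L(\omega_s)=\pi_{j-1}^*L(\omega_s)$. Hence $L(\mu)-\sum D_j$ is a combination of the nef classes $\pi_j^*L(\omega_s)$ with $s$ occurring in $y_j$. The coefficient of such a class is $\sigma-r-l$, where:

- $r$ is the $\omega_s$-coefficient of $\lambda_j$;
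- $-l$ is the $\omega_s$-coefficient of $y\lambda$ for the next block containing $s$, or of $\mu$ if there is none;
- $\sigma$ is the sum of the $\omega_s$-coefficients of $y\lambda$ over the blocks in between, or over all later blocks if there is no next one.

We claim that
$$r+l\le\sigma\quad\text{and}\quad l<\sigma.\tag{2}$$

Let $s=x$ be long, so that $r,l\le1$. If there is no next block, then $l\le-1$ and (2) holds. Otherwise $\sigma\ge2$, unless the only block in between is a light $c$ or $\bar x$; in those two cases $\sigma=1$.

- If it is a light $c$, the three blocks are $x,c,T$. So $l=0$.
- If it is $\bar x$, the next block is not $x$, by $(*)$. So it is $U_x$ with weight $\omega_c$, and again $l=0$.

Let $s=c$, so that $r,l\le2$. Then $\sigma\ge4$, unless only one long letter $x$ contributes and $\sigma=2$. In that case the next block is not a heavy $c$, since this would produce $cxcx$, against $(*)$. So $l\le1$, and (2) holds if $y_j$ is not heavy.

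If $y_j$ is heavy, then $y_1\cdots y_{j+1}$ ends with $xcx$. A next block exists because $R$ is not special, and by $(*)$ it is not $c$. So it is $U_{\bar x}$ with weight $\frac12\omega_{\bar x}$, and $l=0$. This proves (2).

*Step 4.* For a small rational $\eta>0$ put $D'=\sum_j(1-\eta^j)D_j$. Then $N=L(\mu)-D'$ is still nef. Indeed, a coefficient with $r>0$ changes by $r\eta^j+O(\eta^{j+1})$, and a coefficient with $r=0$ is strictly positive by (2).

The divisor $D=D'-\sum_{\rm heavy}\partial_i$ has coefficients in $[0,1)$, and $\mathcal L=K_Z+D+N+L(\rho^J)$. Lemma 2.2 finishes the proof. ∎

## §3 Wronskian equations

Let $\mathbb K=\mathbf F_{q^3}$, with trace ${\rm Tr}$ and norm ${\rm Nm}$ over $k$. We regard $\mathbb K$ as a three dimensional $k$-algebra. Over $\bar k$ it becomes $\bar k^3$, with coordinates $u^1,u^2,u^3$ and componentwise product. All three coordinates of a nonzero $k$-point are nonzero.

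Fix a determinant on $\mathbb K$, and define a cross product by ${\rm Tr}((u\times v)w)=\det(u,v,w)$. Over $\bar k$ it is a multiple of the usual one. Thus, for a constant $c_0\ne0$,
$$(wu)\times(wv)={\rm Nm}(w)\,w^{-1}(u\times v),\qquad (u\times v)\times(u\times w)=c_0\det(u,v,w)\,u.\tag{3}$$

A section $f$ of $L(\omega_s)$ is constant along panels of types other than $s$. Along $s$-panels it is linear, and we write
$$f(z\,x_s(\xi))=f(z)+\xi f'(z).$$

**The complete case.** The unknowns are $\mathbb K$-valued sections $\tau_s$ of $L(\omega_s)$. The equations are
$$\tau_s\times\tau_s'=\prod_{t\ne s}\tau_t.\tag{$E_s$}$$

**The triangle case.** Let $V=k^4$ with a symplectic form $\langle\,,\rangle$, and let $\Lambda\subset\bigwedge^2V$ be the kernel of the form. The decomposable elements of $\Lambda$ represent Lagrangian planes, and they form a nondegenerate quadric. Choose a linear surjection $pr:\Lambda\to\mathbb K$ whose kernel is an anisotropic plane. Over $\bar k$ this kernel is spanned by two conjugate Lagrangians, which we call *bad*.

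There is a quadratic map $\nu:V\to\mathbb K$ such that
$$pr(\psi\wedge u)\times pr(\psi\wedge v)=\langle u,v\rangle\,\nu(\psi)\qquad(u,v\in\psi^\perp).\tag{4}$$
Indeed, the left side is alternating on $\psi^\perp/\psi$, so (4) defines a regular map on $V\setminus0$, homogeneous of degree two.

If $\nu(\psi)\ne0$, then $pr$ maps $\psi\wedge\psi^\perp$ isomorphically onto $\{u:{\rm Tr}(\nu(\psi)u)=0\}$. The map $\nu$ vanishes exactly on the bad Lagrangians. It vanishes at no nonzero $k$-point, because the kernel of $pr$ is anisotropic.

The unknowns are $\mathbb K$-valued sections $\tau_a,\tau_b$ of $L(\omega_a),L(\omega_b)$, and a $V$-valued section $\psi$ of $L(\omega_c)$. The equations are
$$\tau_a\times\tau_a'=\nu(\psi)\tau_b,\tag{$E_a$}$$
$$\tau_b\times\tau_b'=\nu(\psi)\tau_a,\tag{$E_b$}$$
$$\langle\psi,\psi'\rangle=0,\qquad pr(\psi\wedge\psi')=\tau_a\tau_b.\tag{$E_c$}$$

In both cases the two sides of $(E_s)$ have weight $2\omega_s-\alpha_s$, so they are constant along $s$-panels.

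**Theorem 3.1.** *In both cases the equations have a solution on $G/B$, defined over $k$, in which no unknown vanishes at the base chamber.*

The proof occupies the next two sections. Here we fix the initial values.

In the complete case choose $\tau_s\in\mathbb K^\times$ with ${\rm Tr}\prod\tau_s=0$.

In the triangle case choose a rational Lagrangian $\psi\wedge\psi'$ not orthogonal to the kernel of $pr$. One exists because rational Lagrangians span $\Lambda$. It meets neither bad Lagrangian. Put $\tau_b=1$ and $\tau_a=pr(\psi\wedge\psi')$.

In either case the right side of the equation for $\tau_s$ is trace-orthogonal to $\tau_s$, so we can solve for $\tau_s'\in\mathbb K$. This defines the unknowns on the panels of the base chamber.

## §4 Extension over residues

For $R=gW_J$ let $Y_R$ be the Schubert variety of the longest element of $R$. It is swept out by the $J$-residues through $S_g$. The corresponding bundle of residues over $Z=Z_g$ maps birationally onto $Y_R$, so we may construct sections on that bundle. We use the word for $g$ from Theorem 2.1.

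Throughout this section we are given compatible *old data*, defined over $k$:

- the unknowns on $S_{gs}$, satisfying $(E_s)$, for each $s\in J$;
- the unknowns on each $Y_{R'}$ with $R'<R$ of type $J$, satisfying both equations of type $J$.

The second item covers the residues over $\partial$. We also assume the following, on $Z$ and on each $\partial_i$.

**(G)** Each unknown vanishes in codimension at least 3. The vector $\nu(\psi)$, and each pair of coordinates of a $\tau_s$, vanish in codimension at least 2. No coordinate of a $\tau_s$ or of $\nu(\psi)$ vanishes identically.

An *extension* means an extension of the old data to $Y_R$, over $k$, satisfying both equations of type $J$. Unknowns of types outside $J$ are extended as constants along residues.

Let $Z^\circ\subset Z$ be the open set where no unknown vanishes. Since $Z$ is smooth and the complement has codimension at least 3, line bundles have the same $H^0$ and $H^1$ on $Z$ and on $Z^\circ$.

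We shall use this in the following way. Suppose a linear problem is locally solvable on $Z^\circ$, uniquely up to adding $\varphi f$, where $f$ is one of the unknowns and $\varphi$ is a section of $L(-\gamma)$. Suppose also that on $\partial$ the old data differ from each local solution by such a term. Then the local solutions which restrict to the old data form a torsor under $L(-\gamma)-\partial$. When Theorem 2.1 applies, we get a solution on $Z$ which restricts to the old data.

**Lemma 4.1.** *Let $R$ be a plane, of type $\{a,b\}$. Then an extension exists. If compatible data satisfying $(E_a)$ are also given on $S_{gba}$, the extension can be chosen to agree with them.*

Proof: Write $\nu$ for $\nu(\psi)$ or for $\prod_{r\ne a,b}\tau_r$, according to the case. Let $v_1,v_2,v_3$ be the standard basis for $SL_3$, with $x_a(\xi)v_1=v_1+\xi v_2$ and $x_b(\xi)v_2=v_2+\xi v_3$.

On $Z$ put $A_1=\tau_a$ and $A_2=\tau_a'$. We look for $A_3$ with
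$$A_1\times A_3=\nu\tau_b'.$$
By $(E_b)$ we have ${\rm Tr}(A_1\nu\tau_b')=0$, so this is locally solvable on $Z^\circ$. The solution is unique up to multiples of $A_1$, with $\gamma=\alpha_a+\alpha_b$. Theorem 2.1(i) gives a global $A_3$ which restricts to the old data.

If data on $S_{gba}$ are given, we instead define $A_3$ by $\tau_a'(z\,x_b(\xi))=A_2+\xi A_3$. The required equation is then the coefficient of $\xi$ in $(E_a)$.

Let $A$ be the linear map with $Av_i=A_i$. For $h\in SL_3$ put
$$\tau_a(zh)=Ahv_1,\qquad \tau_b(zh)=\nu^{-1}(Ahv_1\times Ahv_2).$$
The products $A_1\times A_2$ and $A_1\times A_3$ are divisible by $\nu$. For $j\ne i$ we have
$$A_1^j(A_2\times A_3)^i=A_2^j(A_1\times A_3)^i-A_3^j(A_1\times A_2)^i .$$
By (G), this shows that $\nu^{-1}(A_2\times A_3)$ is regular off codimension two, hence everywhere. So $\tau_b$ is regular.

Equation $(E_a)$ holds by definition. By (3), equation $(E_b)$ holds up to the factor $c_0\det A/{\rm Nm}(\nu)$. This factor does not depend on $h$, and it equals 1 at $h=1$. ∎

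**Lemma 4.2.** *Let $R$ be a quadrangle, of type $\{a,c\}$.*

(i) *If $R$ is not special, an extension exists. If compatible data satisfying $(E_c)$ are also given on $S_{gac}$, the extension can be chosen to agree with them.*

(ii) *If compatible data satisfying $(E_a)$ are given on $S_{gca}$, there is an extension which agrees with them.*

Proof: Take a basis $v_1,\dots,v_4$ for $Sp_4$ in which $x_c(\xi)$ adds $\xi v_2$ to $v_1$ and $\xi v_4$ to $v_3$, and $x_a(\xi)$ adds $\xi v_3$ to $v_2$. The invariant form is given by $(v_2,v_3)=-(v_1,v_4)=1$.

On $Z$ put $\psi_1=\psi$, $\psi_2=\psi'$ and $\delta={\rm Nm}(\tau_b)$. We look for $\psi_3,\psi_4$ with
$$\langle\psi_1,\psi_3\rangle=0,\qquad pr(\psi_1\wedge\psi_3)=\tau_b\tau_a',\tag{5}$$
$$\langle\psi_1,\psi_4\rangle=-\delta,\qquad\langle\psi_2,\psi_4\rangle=\langle\psi_3,\psi_4\rangle=0.\tag{6}$$

*Local solutions.* By $(E_a)$ we have ${\rm Tr}(\nu(\psi)\tau_b\tau_a')=0$. So where $\nu(\psi)\ne0$, a unique element of $\psi_1\wedge\psi_1^\perp$ projects to $\tau_b\tau_a'$. By (G) it extends regularly to $Z$. Hence (5) is locally solvable on $Z^\circ$, up to multiples of $\psi_1$, with $\gamma=\alpha_a+\alpha_c$.

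From (3), (4) and $(E_a)$ we get $\langle\psi_2,\psi_3\rangle=\delta$. Choose locally $u$ with $\langle\psi_1,u\rangle=1$. Then
$$\psi_4=-\delta u+\langle\psi_2,u\rangle\psi_3-\langle\psi_3,u\rangle\psi_2\tag{7}$$
solves (6). The solution is unique up to multiples of $\psi_1$, with $\gamma=\alpha_a+2\alpha_c$. By (G), these uniqueness statements also hold on each $\partial_i$.

*A solution gives an extension.* The linear map $\Psi$ with $\Psi v_i=\psi_i$ multiplies the symplectic form by $\delta$. For $h\in Sp_4$ put
$$\psi(zh)=\Psi hv_1,\qquad\tau_a(zh)=\tau_b^{-1}pr(\Psi hv_1\wedge\Psi hv_2).$$
Then $(E_c)$ is clear, and $(E_a)$ follows from (3) and (4).

It remains to see that $\tau_a$ is regular. Since $\langle\psi_2,\psi_3\rangle=\delta$, the bivector $\psi_2\wedge\psi_3$ is, modulo $\delta$, a combination of $\psi_1\wedge\psi_2$ and $\psi_1\wedge\psi_3$ with regular coefficients on $Z^\circ$. By (7) the same holds for every $\psi_i\wedge\psi_j$. The projections of those two bivectors are divisible by $\tau_b$, and so is $\delta$.

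*Part (i).* Find a global $\psi_3$ by Theorem 2.1(ii). If data on $S_{gac}$ are given, define it instead by $\psi'(z\,x_a(\xi))=\psi_2+\xi\psi_3$; then (5) follows from $(E_c)$. Now find a global $\psi_4$ by Theorem 2.1(iii).

*Part (ii).* Take a local solution. The value of $\tau_a'(z\,x_c(\xi))$ which it produces and the given value both satisfy $(E_a)$. They are quadratic in $\xi$ and agree at $\xi=0$. So they differ by $(\varphi_1\xi+\varphi_2\xi^2)\tau_a$, with $\varphi_1,\varphi_2$ regular.

The general local solution is obtained by the change
$$\psi_3\mapsto\psi_3+f_1\psi_1,\qquad\psi_4\mapsto\psi_4-f_1\psi_2+f_2\psi_1 .$$
Since
$$\tau_a'(z\,x_c(\xi))=\tau_b^{-1}pr\big((\psi_1+\xi\psi_2)\wedge(\psi_3+\xi\psi_4)\big),$$
this change adds $-(2f_1\xi+f_2\xi^2)\tau_a$. As $q$ is odd, exactly one local solution reproduces the given data. These solutions glue. The same uniqueness on each $\partial_i$ shows that they restrict to the old data. ∎

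## §5 Gluing

We now prove Theorem 3.1 by treating the cosets $R$ one at a time, in order of increasing length.

**The start.** For the cosets of length zero, apply §4 with $Z$ a point. The varieties $Y_R$ meet only in the base chamber and its panels, so the results are compatible.

No unknown vanishes on $S_y$ for $\ell(y)\le2$. Indeed, the maps $A$ and $\Psi$ are invertible. In a quadrangle, $\tau_a$ vanishes only at the bad Lagrangians, while every Lagrangian occurring on such an $S_y$ meets the initial one.

On the panels of the base chamber $\nu(\psi)$ has no zero. Two coordinates of $\tau_s$ have no common zero there, since all coordinates of $\tau_s\times\tau_s'$ are nonzero. At the base chamber all coordinates of $\tau_s$ and $\nu(\psi)$ are nonzero.

By Lemma 1.1, condition (G) now holds on every $Z_w$ on which the unknowns will be defined, whatever choices are made later.

**Ties.** Call a coset $wW_s$, with $w$ shortest, an *edge*. It is a *tie* if $w$ has two descents $t,r$, and $wt$, $wr$ are the shortest elements of $wW_{\{s,t\}}$, $wW_{\{s,r\}}$ respectively. A tie joins these two cosets, which have equal length. The only edges of $gW_{\{s,t\}}$ that can tie it to another coset are $gtW_s$ and $gsW_t$. Each ties it to at most one.

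**Lemma 5.1.** *In the complete case, the graph of cosets and ties is a union of disjoint paths.*

Proof: Degrees are at most two, so we must exclude cycles. For successive ties $w_iW_{s_i}$ we have $w_{i+1}=w_is_{i+1}s_i$, and $s_{i-1},s_{i+1}$ are the two descents of $w_i$. So $w_0^{-1}w_n=s_1s_0\,s_2s_1\cdots s_ns_{n-1}$, and any three consecutive letters in this word are distinct. No braid move applies, so the word is reduced, and $w_n\ne w_0$. ∎

**Lemma 5.2.** *In the triangle case, no tie joins two special quadrangles.*

Proof: Such a tie would be $h\,aba\,W_c$, with $h$ shortest in $hW_{\{a,b\}}$. The shortest elements of the two quadrangles would be $hab$ and $hba$. Since they are special, both $ha$ and $hb$ would end with $c$. We show that no $h$ has this property.

Take a shortest one. As $ha$ has descents $a,c$, the element $h$ ends with $cac$. Likewise it ends with $cbc$. So $hc$ has descents $a,b$, and $hc=h_1aba$ with $h_1$ shortest in its coset.

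Now $h_1ab=hca$ has descents $b,c$. Hence it ends with $cbcb$, and $h_1a$ ends with $c$. By symmetry so does $h_1b$. This contradicts the choice of $h$. ∎

**The order.** In the complete case, treat each path of ties from one end to the other. A coset is then tied to at most one earlier coset, and Lemma 4.1 gives an extension which agrees with the data on that tie.

In the triangle case, treat the cosets of a given length as follows.

1. First take the planes, using Lemma 4.1. They are not tied to each other.
2. Next take the special quadrangles. Here $gc$ ends with $b$, so the edge $gcW_a$ lies in a plane of length at most $\ell(g)$, which has been treated. Use Lemma 4.2(ii). By Lemma 5.2, the edge $gaW_c$ is not a tie to an earlier coset.
3. Finally take the other quadrangles. Here $gc$ does not end with $b$, so $gcW_a$ is not a tie. Use Lemma 4.2(i), with the data on $S_{gac}$ if $gaW_c$ is a tie to an earlier coset.

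The old data required in §4 are always available. Indeed, if $r$ is a descent of $g$, then $gW_s$ lies in the shorter coset $gW_{\{s,r\}}$.

So we can always choose an extension which agrees with earlier data on all ties joining $R$ to earlier cosets. The next lemma completes the proof of Theorem 3.1.

**Lemma 5.3.** *Such an extension agrees with all earlier data.*

Proof: Call an edge of $R=gW_J$ *old* if it lies in an earlier coset. We first make an observation.

$(**)$ If $w\in R$ has descents $t\in J$ and $r\notin J$, then $wW_{\{t,r\}}$ is earlier than $R$.

To see this, note that $w$ is not the longest element of $R$, since it has only two descents. So $\ell(w)\le\ell(g)+2$ for a plane, and $\ell(w)\le\ell(g)+3$ for a quadrangle. On the other hand $w$ is the longest element of $wW_{\{t,r\}}$. That coset is therefore shorter than $R$, or else it is a plane of the same length as the quadrangle $R$. This proves $(**)$.

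Suppose the orbit indexed by $w$ lies in $Y_R$ and in an earlier $Y_{R'}$. If $w\notin R$, or $w=g$, we have agreement by construction. Otherwise, replacing $R'$ by a smaller coset, we may assume $w\in R'$. Then $w$ has a descent in each of the two types. If the types meet, $w$ lies in an old edge. If they do not, the same follows from $(**)$.

It remains to prove agreement on $S_{ws}$ for each old edge $wW_s$. We use induction on $\ell(w)$; the case $w=g$ holds by construction.

Let $w\ne g$ and $J=\{s,t\}$, and let $wW_{\{s,r\}}$ be the earlier coset. Then $t$ and $r$ are the descents of $w$. If the edge is a tie, we have agreement by our choice. If it is not, $w$ ends with $st$ or with $sr$.

By $(**)$ and induction, the new and the earlier data agree on $S_w$. They also agree on the $s$-panels through $S_{w'}$ for all $w'<w$. Indeed, $w'W_s$ either lies in a smaller coset of type $J$, or is a shorter old edge of $R$.

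On $S_{ws}$ only the unknown $f$ of type $s$ can still differ. Both versions satisfy $(E_s)$. By (G), their derivatives on $Z_w$ differ by $\varphi f$, with $\varphi$ a regular section of $L(-\alpha_s)$. We have just seen that $\varphi$ vanishes on $\partial$. By Lemma 1.2, $\varphi=0$. ∎

## §6 The lattices

Fix a solution from Theorem 3.1 and restrict it to $k$-points.

No unknown vanishes at a chamber of $X$. Indeed, suppose this holds at one chamber. Since $\mathbb K$ is a field, the right side of each $(E_s)$ is nonzero there. So the unknown $f$ of type $s$ and its derivative $f'$ are independent, and $f$ has no zero on the $s$-panel. The claim spreads along galleries.

We define a map $\kappa$ from the chambers of $X$ to a finite set $F$.

- In the complete case, $F$ is the set of the $q+1$ lines in $\ker{\rm Tr}$, and $\kappa$ is the line spanned by $\prod\tau_s$.
- In the triangle case, $F$ is the set of the $(q+1)^2(q^2+1)$ isotropic flags of $V$, and $\kappa=(k\psi\subset k\psi+k\psi')$. The Lagrangian in this flag is determined by $k\psi$ and $k\tau_a\tau_b$.

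**Lemma 6.1.** *The map $\kappa$ is onto, and it is injective on panels. If $\kappa(C)=\kappa(C')$ and $|J|=2$, there is an isomorphism between the $J$-residues of $C$ and $C'$ which commutes with $\kappa$ and takes $C$ to $C'$.*

Proof: At $k$-points the maps $\Psi$ and $A$ of §4 are invertible. So on a residue of type $B_2$, the map $\kappa$ is an isomorphism onto the symplectic quadrangle $F$.

On a residue of type $A_2$, the pair $(\tau_a,\tau_b)$ is an isomorphism onto the flags
$$\{(u,v)\in(\mathbb K^\times/k^\times)^2:\ {\rm Tr}(\nu uv)=0\}$$
of a projective plane. Within this residue $\kappa$ amounts to $\nu uv$, which is injective on panels and takes every value in $\ker{\rm Tr}$ up to scalars. If $C,C'$ correspond to $(u_0,v_0)$ and $(u_1,v_1)$ in their residues, take the isomorphism
$$(u,v)\mapsto(uu_1/u_0,\ vv_1/v_0).\qquad∎$$

Proof of Theorems 1 and 2: Put
$$\Gamma=\{\gamma\in Aut(X):\kappa\circ\gamma=\kappa\}.$$
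Since $\kappa$ is injective on panels, $\Gamma$ acts freely on chambers.

Let $\kappa(C)=\kappa(C')$. By Lemma 6.1, each gallery starting at $C$ has a unique companion starting at $C'$, with the same type and the same values of $\kappa$. By the same lemma, a closed subgallery within a rank two residue has a closed companion.

In a building all closed galleries are generated by those in rank two residues [21, Theorem 4.3]. So the endpoint of the companion depends only on the endpoint of the gallery. This defines an element of $\Gamma$ taking $C$ to $C'$, whose inverse is obtained by exchanging $C$ and $C'$.

The orbits of $\Gamma$ on chambers are therefore the fibres of $\kappa$, and $\Gamma$ is a cocompact lattice. In the complete case every panel maps bijectively onto $F$, so $\Gamma$ is simply transitive on the panels of each type. It is Kazhdan for large $q$ because $Aut(X)$ is [10].

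In the triangle case $X$ is CAT($-1$), so $\Gamma$ is Gromov hyperbolic. For Kazhdan's property we use the criterion of Ershov and Jaikin-Zapirain [11, Theorem 5.9], in the form given in [3, §2]. It shows that $Aut(X)$ is Kazhdan if
$$\varepsilon_0^2+\varepsilon_1^2+\varepsilon_2^2+2\varepsilon_0\varepsilon_1\varepsilon_2<1,$$
where $1-\varepsilon_i$ are the smallest positive Laplace eigenvalues of the three links. For one projective plane and two quadrangles of order $q$,
$$\varepsilon_0=\frac{\sqrt q}{q+1},\qquad\varepsilon_1=\varepsilon_2=\sqrt2\,\varepsilon_0 .$$
The condition becomes $5\varepsilon_0^2+4\varepsilon_0^3<1$, which holds for $q\ge5$. The lattice $\Gamma$ inherits the property. ∎
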